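\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
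\DeclareMathOperator{\err}{err}

\begin{document}

\title{Bounded drifts and non-Brownian filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that a bounded drift can turn the Wiener filtration into one that no Brownian motion generates. This answers a question left open by Dubins, Feldman, Smorodinsky and Tsirelson in 1996. We construct an arbitrarily small, continuous, path-dependent drift whose stochastic differential equation has no solution in the filtration of a Brownian motion of any dimension. We also find the exact H\"older exponent at which the phenomenon stops. Our drift is H\"older continuous of every order $\alpha<1/3$ in the $L^1$ norm of the past, whereas every bounded drift that is H\"older continuous of order $1/3$ in this norm has a Brownian filtration. The construction combines the accumulation of small biases with a random hash whose seed is read from the path.
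\end{abstract}

\section{Introduction}

A change of measure on Wiener space is the standard way to solve a stochastic differential equation with an irregular drift. It underlies the weak formulation of stochastic control and of Schr\"odinger bridge problems. Given a bounded non-anticipative functional $b$, Girsanov's theorem produces a law $\Q^b$, equivalent to the Wiener measure $\PP$, under which the canonical process solves
\begin{equation}\label{eq:sde}
\dd X_t=b(t,X)\,\dd t+\dd W_t,\qquad X_0=0,\qquad t\in[0,1].
\end{equation}
The drawback is that $X$ need not be a function of the noise $W$, as Tsirelson \cite{Ts75} showed. In his example the defect can be repaired, because another Brownian motion generates the filtration of $X$; see \'Emery and Schachermayer \cite{ES2}. Since $W$ always has the predictable representation property, one may hope that such a repair is always possible. This question goes back to Stroock and Yor \cite{SY}.

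\medskip
Dubins, Feldman, Smorodinsky and Tsirelson \cite{DFST} found a measure $\Q\sim\PP$ under which no Brownian motion generates the canonical filtration. Feldman and Tsirelson \cite{FT} then made $\dd\Q/\dd\PP$ uniformly close to $1$. These constructions control the density but not the drift. Whether a \emph{bounded} drift can have the same effect was left open in \cite{DFST}; see also the survey \cite{Ts98}. To the best of our knowledge the question has remained open. We answer it, and we determine how much regularity of $b$ rules the phenomenon out.

\paragraph*{Non-entropic divergences and couplings in real time.}
Hern\'andez and Tangpi \cite{HT} measure a change of law on path space by a general convex divergence
\[
\Ic_\ell(\Q|\PP):=\mathbb E^{\PP}\big[\ell(\dd\Q/\dd\PP)\big].
\]
Unlike relative entropy, such a divergence does not split into a sum of conditional divergences. They deal with this by parametrizing $\Q$ by its drift and carrying the density process as an extra state variable. A similar failure of additivity appears in our construction.

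Put a small drift on an interval and cut the interval into $n$ cells. The normalized increments are then shifted by some $\mu\asymp n^{-1/2}$. The conditional entropies of the cells add up to $n\mu^2/2$, which does not depend on $n$. For total variation, that is $\ell(z)=|z-1|/2$, the conditional divergences add up to order $n\mu\asymp\sqrt n$. A coupling that is built in real time pays this second sum. Hence two copies of $X$ with different drifts must differ somewhere, however close their laws are.

It remains to feed this difference into the next drift. The place where the copies differ is one among very many, and a small drift can pass on only a few bits. We therefore compress the path with a random linear hash, whose seed is read from the path \emph{after} the data. The seed is passed on together with the hash value. A coupling can then avoid a difference in the hash values only by creating a difference in the seeds.

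\paragraph*{Main results.}
Let $\|x\|_t:=\int_0^t|x_s|\,\dd s$, and consider bounded drifts such that
\begin{equation}\label{eq:holder}
|b(t,x)-b(t,y)|\le L\|x-y\|_t^{\alpha}\quad\text{for all }t,x,y.
\end{equation}
Theorem \ref{thm:counter} gives an arbitrarily small continuous drift that satisfies \eqref{eq:holder} for every $\alpha<1/3$ and whose filtration is not Brownian. In fact \eqref{eq:sde} then has no solution in any Brownian filtration. Corollary \ref{cor:density} makes the drift and $\dd\Q/\dd\PP-1$ uniformly small at the same time. Theorem \ref{thm:critical} shows that the exponent is sharp: if \eqref{eq:holder} holds with $\alpha=1/3$, then some Brownian motion generates the filtration. This does not come from strong solvability, which can fail for every $\alpha<1$ (Proposition \ref{prop:nostrong}).

\paragraph*{Related literature.}
The examples in \cite{DFST,FT} rest on Vershik's theory of decreasing sequences of $\sigma$-fields \cite{Ve}. Schachermayer \cite{Sch} gave a variant of their construction. The contrast between square-summable and summable biases is already at work in these papers. Testing a filtration by coupling it with itself is Tsirelson's idea of cosiness \cite{Ts97}. We use it in the form developed by \'Emery and Schachermayer \cite{ES3} and by \'Emery \cite{Em}. In \cite{ES1}, a non-Brownian filtration is produced by a change of time. The couplings involved are the bicausal ones of causal transport \cite{La}. Our hash is the four-wise independent sketch of Alon, Matias and Szegedy \cite{AMS}, used in the spirit of universal hashing \cite{CW}.

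On the positive side, \eqref{eq:sde} has a strong solution if $b$ is Lipschitz in the path, or if $b$ is bounded and depends only on $(t,x_t)$ \cite{Zv}. Our proof of Theorem \ref{thm:critical} uses a discrete version of the sticky coupling of Eberle and Zimmer \cite{EZ}. It ends with a Baire category argument of the kind introduced in ergodic theory by Burton and Rothstein \cite{BR}.

\paragraph*{Organization of the paper.}
Section \ref{sec:problem} fixes the definitions, and Section \ref{sec:main} contains the results and some examples. Section \ref{sec:prelim} collects four lemmas, which are used for the proofs in Section \ref{sec:proofs}. Three elementary facts are proved in the appendix.

\paragraph*{Frequently used notation.}
We let $\Omega:=\{x\in C([0,1];\R):x_0=0\}$, with the uniform norm and the Wiener measure $\PP$. The filtration $\F=(\Fc_t)$ is the $\PP$-augmented canonical one. We write $\bP$ and $\bE$ for probability and expectation on whichever filtered space is under discussion, and all filtrations are augmented. The Euclidean norm is $|\cdot|$. The letter $C$ denotes a constant that may change from line to line. It is universal unless stated otherwise.

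\section{Problem statement}\label{sec:problem}

A \emph{drift} is a bounded Borel map $b:[0,1]\times\Omega\to\R$ such that $b(t,x)=b(t,x_{\cdot\wedge t})$. A \emph{solution} of \eqref{eq:sde} in a filtration $\G=(\Gc_t)$ is a continuous $\G$-adapted process $X$, with $X_0=0$, such that $W:=X-\int_0^\cdot b(t,X)\,\dd t$ is a $\G$-Brownian motion. By Girsanov's theorem every solution has the law $\Q^b:=Z_1\cdot\PP$, where
\begin{equation}\label{eq:density}
Z_t:=\exp\Big(\int_0^tb(s,X)\,\dd X_s-\frac12\int_0^tb(s,X)^2\,\dd s\Big).
\end{equation}
In particular, changing $b$ on a $\dd t\otimes\PP$-null set has no effect. We say that $b$ is \emph{$\alpha$-H\"older} if \eqref{eq:holder} holds for some $L$.

\begin{definition}
A \emph{Brownian realization} of $b$ is a solution of \eqref{eq:sde} in the filtration generated by a Brownian motion $B$ of dimension $d\in\mathbb N\cup\{\infty\}$ and by an independent real random variable $U$ known at time $0$.
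\end{definition}

The problem is to decide whether, for every drift $b$, some $\Q^b$-Brownian motion generates $\F$. If one does, then the canonical process is a Brownian realization of $b$. So is any strong solution.

\paragraph*{Couplings in real time.}
Our obstruction to Brownian realizations is stated in terms of the following notion.

\begin{definition}
A \emph{real-time coupling} for $b$ is a pair $(X,X')$ of solutions of \eqref{eq:sde} in one and the same filtration. It is \emph{separated} if, for some $u>0$, the driving Brownian motions $W$ and $W'$ form a two-dimensional Brownian motion on $[0,u]$.
\end{definition}

\paragraph*{Regularity of the drift.}
The positive result holds under the following condition, which every $1/3$-H\"older drift satisfies.

\begin{assumption}\label{ass:reg}
There are $L\ge0$ and a nondecreasing function $\varpi:\R_+\to\R_+$ with $\varpi(0+)=0$ such that
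\[
|b(t,x)-b(t,y)|\le\varpi(|x_t-y_t|)+L\|x-y\|_t^{1/3}\quad\text{for all }t,x,y.
\]
\end{assumption}

\section{Main results and Examples}\label{sec:main}

\subsection{A bounded drift with a non-Brownian filtration}

\begin{theorem}\label{thm:counter}
For every $\eps>0$ there is a continuous drift $b$ such that:
\begin{enumerate}
\item[$(i)$] $|b|\le\eps$, and $b$ is $\alpha$-H\"older for every $\alpha\in(0,1/3)$;
\item[$(ii)$] $b$ has no Brownian realization. In particular, no $\Q^b$-Brownian motion generates $\F$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem extends to state processes in $\R^m$, with the drift $(b(t,x^1),0,\dots,0)$. Indeed, the first coordinate of a Brownian realization of this drift would be a Brownian realization of $b$.
\end{remark}

By stopping the density process, we can impose the bound of \cite{FT} as well. The resulting law is an optimal non-entropic bridge in the sense of \cite{HT}.

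\begin{corollary}\label{cor:density}
For every $\eps\in(0,1)$ there is a drift $\hat b$ with no Brownian realization such that
\[
|\hat b|\le\eps\qquad\text{and}\qquad 1-\eps\le\frac{\dd\Q^{\hat b}}{\dd\PP}\le1+\eps .
\]
Moreover, let $\ell:\R_+\to\R$ be strictly convex and differentiable on $(0,\infty)$. Then there is a bounded measurable cost $\Gamma$ on $\Omega$ for which $\Q^{\hat b}$ is the unique minimizer of $\mathbb E^{\Q}[\Gamma]+\Ic_\ell(\Q|\PP)$ over all probability measures $\Q\ll\PP$.
\end{corollary}

\subsection{The critical exponent}

Given a drift $b$, we work on $(\Omega,\F,\Q^b)$. Let $\Hc$ be the set of $\F$-predictable processes with values in $\{-1,1\}$. It is a complete metric space for the distance of $L^2(\dd t\otimes\Q^b)$. For $H\in\Hc$, the process $B^H:=\int_0^\cdot H_t\,\dd W_t$ is an $\F$-Brownian motion.

\begin{theorem}\label{thm:critical}
Let Assumption \ref{ass:reg} hold. Then $B^H$ generates $\F$ for every $H$ in a dense $G_\delta$ subset of $\Hc$. In particular, $\F$ is a Brownian filtration under $\Q^b$.
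\end{theorem}

\begin{remark}
Theorems \ref{thm:counter} and \ref{thm:critical} show that all $\alpha$-H\"older drifts have a Brownian filtration if and only if $\alpha\ge1/3$. This threshold refers to the $L^1$ norm. The drift of Theorem \ref{thm:counter} is also H\"older continuous of every order below $1/3$ in the uniform norm. For that norm we do not know what happens for exponents in $[1/3,1)$.
\end{remark}

\subsection{Examples}

\paragraph*{Distributed delay.}
Theorem \ref{thm:critical} applies to
\[
b(t,x)=F\Big(t,x_t,\int_0^tk(t,s,x_s)\,\dd s\Big).
\]
Here $k$ is Borel, $k(\cdot,\cdot,0)$ is bounded, and $k$ is Lipschitz in its last variable. The function $F$ is bounded and Borel, uniformly continuous in its second variable and $1/3$-H\"older in its third. All these bounds are uniform in the remaining variables. The choice $k(t,s,z)=z$ gives a Langevin equation. For comparison, the pathwise uniqueness theorem of Chaudru de Raynal \cite{CdR} for such equations asks for an exponent above $2/3$ in the third variable.

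\paragraph*{Equations without a strong solution.}
The next example is a variation on \cite{Ts75}. Its filtration is Brownian by Theorem \ref{thm:critical}, although $W$ does not generate it.

\begin{proposition}\label{prop:nostrong}
There is a continuous drift that is $\alpha$-H\"older for every $\alpha\in(0,1)$ and for which \eqref{eq:sde} has no strong solution.
\end{proposition}

\section{Preliminaries}\label{sec:prelim}

The first lemma is the classical observation that Brownian filtrations are cosy \cite{Ts97,ES3}.

\begin{lemma}\label{lem:cosy}
Suppose that $b$ has a Brownian realization. Then there are separated real-time couplings $(X,X^u)$, $u\in(0,1)$, on a common probability space, such that $f(X^u)\to f(X)$ in probability as $u\to0$, for every Borel map $f$ from $\Omega$ to a Euclidean space.
\end{lemma}

\begin{proof}
Write $X=\Phi(U,B)$ with $\Phi$ Borel. By martingale representation, $W=\int H(U,B)\cdot\dd B$ for a predictable functional $H$ with $|H|=1$. Let $\tilde B$ be a copy of $B$ independent of $(U,B)$, and let $\G$ be generated by $(U,B,\tilde B)$. Put
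\[
B^u_t:=\tilde B_{t\wedge u}+B_t-B_{t\wedge u},\qquad X^u:=\Phi(U,B^u).
\]
Then $B^u$ is a $\G$-Brownian motion, and $(U,B^u)$ has the law of $(U,B)$. Hence $X^u$ is $\G$-adapted and solves \eqref{eq:sde} with $W^u=\int H(U,B^u)\cdot\dd B^u$. By L\'evy's theorem, $W$ and $W^u$ are $\G$-Brownian motions. Their bracket vanishes on $[0,u]$, so the coupling is separated. Finally, $B^u\to B$ in $\Omega^d$ almost surely, and Lemma \ref{lem:lusin} applies to $f\circ\Phi$.
\end{proof}

The second lemma expresses the non-additivity described in the introduction. Its bound depends on $n\mu$, and it can be small even when the entropy $n\mu^2/2$ is tiny.

\begin{lemma}\label{lem:gap}
Let $n\ge2$ and $1/n\le|\mu|\le1$, and let $(\Gc_k)_{0\le k\le n}$ be a filtration. Suppose that each of $\zeta_k$ and $\zeta_k'$ is $\Gc_k$-measurable, standard Gaussian and independent of $\Gc_{k-1}$. Put $d_k:=\mu+\zeta_k-\zeta_k'$. Then
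\[
\bP\Big(\sum_{k=1}^nd_k^2\le1,\ \Big|\sum_{k=1}^nd_k\Big|\le\frac12\Big)\le\frac{C\log n}{(n\mu)^2}.
\]
\end{lemma}

\begin{proof}
The process $M_k:=\sum_{i\le k}(d_i-\mu)$ is a square-integrable martingale. Let $\nu$ be the first $k$ such that $\sum_{i\le k}d_i^2>1$, or $\nu:=n$ if there is none. A conditional variance is at most the conditional second moment, so Lemma \ref{lem:gauss} gives
\[
\bE[M_\nu^2]\le\bE\Big[\sum_{k\le\nu}d_k^2\Big]\le1+\bE\Big[\max_{k\le n}d_k^2\Big]\le C\log n .
\]
On the event in the statement, $\nu=n$ and $|M_\nu|\ge n|\mu|-1/2\ge n|\mu|/2$. Chebyshev's inequality concludes the proof.
\end{proof}

The last two lemmas explain the exponent $1/3$ from the positive side. An excursion of height $R$ encloses an area of order $R^3$.

\begin{lemma}\label{lem:exc}
Let $r>0$ and $c_0\ge1$, and let $\tau$ be a $\G$-stopping time. On $\{\tau\le1\}$, let $V$ be a continuous adapted process with $V_\tau=r$. Suppose that $\dd V_t=\gamma_t\,\dd t+2\,\dd\tilde W_t$ on $[\tau,\sigma]$, where $\sigma:=\inf\{t\ge\tau:V_t=0\}\wedge1$, $|\gamma|\le c_0$, and $\tilde W$ is a $\G$-Brownian motion. For $0<R\le1/c_0$, put $\sigma^R:=\inf\{t\ge\tau:V_t\ge R\}\wedge\sigma$. Then, on $\{\tau\le1\}$,
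\[
\bP\Big(\max_{[\tau,\sigma]}V\ge R\,\Big|\,\Gc_\tau\Big)\le\frac{2r}R,\qquad
\bE[\sigma^R-\tau\,|\,\Gc_\tau]\le rR,\qquad
\bP\Big(\int_\tau^\sigma V_t\,\dd t>R^3\,\Big|\,\Gc_\tau\Big)\le\frac{3r}R .
\]
\end{lemma}

\begin{proof}
All three bounds are trivial if $R\le r$. Otherwise, let $\phi(v):=v(2R-v)$, which is nonnegative on $[0,R]$. On $[\tau,\sigma^R]$ the drift of $\phi(V)$ is at most $2Rc_0-4\le-2$. Hence
\[
\bE[\phi(V_{\sigma^R})\,|\,\Gc_\tau]+2\,\bE[\sigma^R-\tau\,|\,\Gc_\tau]\le\phi(r)\le2rR.
\]
As $\phi(R)=R^2$, the first two bounds follow. If $V$ stays below $R$ and the integral exceeds $R^3$, then $\sigma^R-\tau>R^2$. This has conditional probability at most $r/R$, which gives the third bound.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $\Psi(m):=m(1+\log^+(1/m))$, with $\Psi(0):=0$. Let $N$ be a finite random integer, and let $a_1,\dots,a_N$ be nonnegative random variables. Suppose that, for some $m\ge0$ and $y_1\in(0,1]$,
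\[
\bE\big[\#\{k\le N:a_k>y\}\big]\le3my^{-1/3}\quad\text{for all }y\in(0,y_1].
\]
Then $\bE\big[1\wedge(\sum_{k\le N}a_k)^{1/3}\big]\le C\Psi(m)$, where $C$ depends only on $y_1$.
\end{lemma}

\begin{proof}
We may assume that $0<m\le1$. Put $y_0:=y_1m^3$. The probability that some $a_k$ exceeds $y_1$ is at most $3my_1^{-1/3}$. For the intermediate terms,
\[
\bE\Big[\sum_{k}a_k^{1/3}\one_{\{y_0<a_k\le y_1\}}\Big]\le3m+\int_{y_0}^{y_1}\frac my\,\dd y=3m+3m\log\frac1m .
\]
For the small terms, Jensen's inequality gives
\[
\bE\Big[\Big(\sum_ka_k\one_{\{a_k\le y_0\}}\Big)^{1/3}\Big]\le\Big(\int_0^{y_0}3my^{-1/3}\,\dd y\Big)^{1/3}\le2m .
\]
The result follows because the cube root is subadditive.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Construction of the drift}\label{sec:construction}

\paragraph*{Cells.}
For an interval $c=[a,a+h]$, called a \emph{cell}, put
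\[
\psi_c(t):=\sin\big(\pi(t-a)/h\big)\one_c(t),\qquad \xi_c(x):=-\sqrt{2/h}\int_c\psi_c'(t)\,x_t\,\dd t .
\]
Since $\sqrt2\,\pi<5$, we have
\begin{equation}\label{eq:lip}
|\xi_c(x)-\xi_c(y)|\le5h^{-3/2}\|x-y\|_{L^1(c)} .
\end{equation}
The function $\psi_c$ vanishes at both ends of $c$, and $\int\psi_c^2=h/2$. So if $X$ is a solution in a filtration $\G$, integration by parts gives
\begin{equation}\label{eq:xi}
\xi_c(X)=\zeta_c+\sqrt{2/h}\int_c\psi_c(t)\,b(t,X)\,\dd t,\qquad \zeta_c:=\sqrt{2/h}\int_c\psi_c\,\dd W .
\end{equation}
The variable $\zeta_c$ is standard Gaussian and independent of $\Gc_a$.

\paragraph*{Parameters.}
We use the windows $I_j:=[2^{-j},2^{-j+1}]$, so that $I_{j+1}$ precedes $I_j$. Set
\[
\theta_j:=2^{-j^2},\qquad K_j:=j^4,\qquad n_j:=2^{2j^2+4j},\qquad q_j:=3j^2,\qquad \delta_j:=2^{-3j^2-11j}.
\]
Cut $I_j$ into $2K_{j+1}n_j$ cells of equal length $h_j$, and put $\mu_j:=\theta_j\sqrt{h_j/2}$. We fix $j_0\ge19$ so large that $2K_{j+1}\le2^j$ for all $j\ge j_0$, and we shall enlarge it below. For $j\ge j_0$,
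\begin{equation}\label{eq:param}
h_j\ge2^{-2j^2-6j},\qquad (n_j\mu_j)^2\ge2^{2j-1},\qquad K_{j+1}(n_j+1)\le2^{q_j},\qquad j(6q_j+3)\le K_j .
\end{equation}

\paragraph*{The key of a window.}
Label the cells in the left half of $I_j$ by $(i,k)$, with $i\le K_{j+1}$ and $k\le n_j$, in lexicographic and chronological order. Denote the associated functions by $\psi^j_{ik}$ and $\xi^j_{ik}$. The \emph{data} of the window is the vector
\[
v_j(x):=\Big(\big(\xi^j_{ik}(x)\big)_{i,k},\ \Big(2\sum_k\xi^j_{ik}(x)\Big)_i\Big)\in\R^{K_{j+1}(n_j+1)} .
\]
The first $4jq_j$ cells in the right half of $I_j$ are the \emph{seed cells}. We group their bits $\one_{\{\xi_c(x)>0\}}$ into $j$ \emph{seeds} $\omega_1(x),\dots,\omega_j(x)\in\{0,1\}^{4q_j}$.

Let $\chi$ be the sign vector of Lemma \ref{lem:hash}, for $q=q_j$ and the dimension of $v_j$. Define the \emph{hash values}
\begin{equation}\label{eq:hash}
\Lambda_l(x):=\big\langle\chi(\omega_l(x)),v_j(x)\big\rangle,\qquad l\le j .
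\end{equation}
Once the seeds are fixed, $\Lambda_l$ is a linear combination of the $\xi^j_{ik}$ with coefficients in $\{\pm1,\pm3\}$.

The \emph{key} $\kappa_j(x)\in\{0,1\}^{K_j}$ lists the $j$ seeds and the binary digits of the $j$ residues $\lfloor2\Lambda_l(x)\rfloor\bmod2^{2q_j+3}$, followed by zeros. There is enough room by \eqref{eq:param}.

\paragraph*{Regularization of the key.}
Let $G_j$ be the set of paths $x$ such that
\[
|\xi_c(x)|>2^{-j}\ \text{ for all seed cells } c,\qquad
\dist\big(\Lambda_l(x),\tfrac12\Z\big)>2^{-j}\ \text{ and }\ |\Lambda_l(x)|\le2^{2q_j}\ \text{ for all } l\le j .
\]
Suppose that $x\in G_j$ and $\|x-y\|_{L^1(I_j)}\le\delta_j$. By \eqref{eq:lip} and \eqref{eq:param}, summing over all cells of $I_j$,
\[
\sum_c|\xi_c(x)-\xi_c(y)|\le5\cdot2^{3j^2+9j}\delta_j\le\tfrac13\,2^{-j}.
\]
So $x$ and $y$ have the same seeds, and their hash values differ by at most $2^{-j}$. Therefore $\kappa_j(y)=\kappa_j(x)$.

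For $i\le K_j$, let $A_{j,i}:=\{y\in G_j:\kappa_{j,i}(y)=1\}$, and define
\[
\tilde\kappa_{j,i}(x):=\Big(1-\delta_j^{-1}\inf_{y\in A_{j,i}}\|x-y\|_{L^1(I_j)}\Big)^+ ,
\]
with $\inf\emptyset=\infty$. This function takes values in $[0,1]$, and it is $\delta_j^{-1}$-Lipschitz for $\|\cdot\|_{L^1(I_j)}$. By what we have just seen, it equals $\kappa_{j,i}$ on $G_j$.

\paragraph*{The drift.}
Each window plays back the key of the previous one, with one bit for each group of $n_j$ cells:
\begin{equation}\label{eq:drift}
b(t,x):=\sum_{j\ge j_0}\theta_j\sum_{i=1}^{K_{j+1}}\tilde\kappa_{j+1,i}(x)\sum_{k=1}^{n_j}\psi^j_{ik}(t).
\end{equation}
For $t\in I_j$, the value $b(t,x)$ depends only on $t$ and on the restriction of $x$ to $I_{j+1}$. The series converges uniformly, so $b$ is a continuous drift, and $|b|\le\theta_{j_0}$. For $t\in I_j$ and $\alpha\in(0,1)$,
\begin{equation}\label{eq:holdcheck}
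|b(t,x)-b(t,y)|\le\theta_j\big(1\wedge\delta_{j+1}^{-1}\|x-y\|_t\big)\le\theta_j\delta_{j+1}^{-\alpha}\|x-y\|_t^\alpha .
\end{equation}
We have $\log_2(\theta_j\delta_{j+1}^{-\alpha})=-(1-3\alpha)j^2+O(j)$. Hence $b$ is $\alpha$-H\"older for every $\alpha<1/3$.

\subsection{Separated couplings stay apart}

Throughout this subsection $b$ is the drift \eqref{eq:drift}. For any solution $X$, formula \eqref{eq:xi} reads
\begin{equation}\label{eq:xi2}
\xi^j_{ik}(X)=\mu_j\tilde\kappa_{j+1,i}(X)+\zeta^j_{ik},\qquad\text{and}\qquad \xi_c(X)=\zeta_c\ \text{ for seed cells }c.
\end{equation}

\begin{lemma}\label{lem:good}
For $j\ge j_0$, we have $\Q^b(G_j^c)\le Cj^32^{-j}$.
\end{lemma}

\begin{proof}
There are $12j^3$ seed cells, and each satisfies $|\zeta_c|\le2^{-j}$ with probability at most $2^{-j}$. Now condition on $\Fc_{2^{-j}}$ and on the seeds. By \eqref{eq:xi2}, the $\xi^j_{ik}(X)$ are then independent Gaussian variables with variance $1$ and means in $[0,1]$. So each $\Lambda_l$ is Gaussian with variance at least $1$, and the mean of $|\Lambda_l|$ is at most $6\cdot2^{q_j}$. By Lemma \ref{lem:gauss} and Markov's inequality, $\Lambda_l$ violates one of its two conditions with probability at most $8\cdot2^{-j}+6\cdot2^{-q_j}$.
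\end{proof}

\begin{proposition}\label{prop:apart}
If $j_0$ is large enough, then every separated real-time coupling $(X,X')$ for $b$ satisfies
\[
\bP\big(\kappa_{j_0}(X)\ne\kappa_{j_0}(X')\big)\ge\frac12 .
\]
\end{proposition}

\begin{proof}
Let $\G$ be the filtration of the coupling, and put
\[
E_j:=\{X\in G_j,\ X'\in G_j,\ \kappa_j(X)\ne\kappa_j(X')\}\in\Gc_{2^{-j+1}} .
\]

\emph{Step 1: early keys differ.} For large $J$, the window $I_J$ lies in the interval on which $W$ and $W'$ are independent. By \eqref{eq:xi2}, the seeds of $X$ and $X'$ in this window are then independent and uniform. So they coincide with probability $2^{-12J^3}$. With Lemma \ref{lem:good}, this gives $\bP(E_J)\to1$ as $J\to\infty$.

\emph{Step 2: different keys produce different data.} Fix $j\ge j_0$, and let $w:=v_j(X)-v_j(X')$. Partition $E_{j+1}$ according to the first index $i$ at which $\kappa_{j+1}(X)$ and $\kappa_{j+1}(X')$ differ, and according to the sign of that difference. Let $A$ be a piece of positive probability. Then $A\in\Gc_{2^{-j}}$, and $\tilde\kappa_{j+1}=\kappa_{j+1}$ along both paths on $A$. By \eqref{eq:xi2}, the variables
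\[
d_k:=\xi^j_{ik}(X)-\xi^j_{ik}(X'),\qquad k\le n_j,
\]
satisfy the hypotheses of Lemma \ref{lem:gap} under $\bP(\cdot\,|A)$, with $\mu=\pm\mu_j$. The discrete filtration is $\G$ sampled at the endpoints of the cells $(i,k)$. The $d_k$ and $2\sum_kd_k$ are coordinates of $w$, so $|w|<1$ implies the event in that lemma. Summing over $A$ and using \eqref{eq:param}, we obtain
\[
\bP\big(E_{j+1}\cap\{|w|<1\}\big)\le\frac{C\log n_j}{(n_j\mu_j)^2}\le Cj^24^{-j} .
\]

\emph{Step 3: different data produce different keys.} Suppose that $X,X'\in G_j$ and $\kappa_j(X)=\kappa_j(X')$. Then the seeds agree. The integers $\lfloor2\Lambda_l(X)\rfloor$ and $\lfloor2\Lambda_l(X')\rfloor$ are congruent modulo $2^{2q_j+3}$ and differ by less than this modulus, so they are equal. By \eqref{eq:hash},
\begin{equation}\label{eq:collision}
\big|\langle\chi(\omega_l(X)),w\rangle\big|<\tfrac12\quad\text{for all }l\le j .
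\end{equation}
The vector $w$ is known at the midpoint of $I_j$. By \eqref{eq:xi2}, the seeds of $X$ are independent, uniform, and independent of $\G$ at that time. Lemma \ref{lem:hash} therefore shows that \eqref{eq:collision} and $|w|\ge1$ hold together with probability at most $(13/16)^j$.

\emph{Step 4: conclusion.} Steps 2 and 3 and Lemma \ref{lem:good} give
\[
\bP(E_{j+1}\setminus E_j)\le\eta_j:=Cj^32^{-j}+Cj^24^{-j}+(13/16)^j ,
\]
where $C$ depends neither on $j_0$ nor on the coupling. Hence $\bP(E_{j_0})\ge\bP(E_J)-\sum_{j\ge j_0}\eta_j$ for all $J>j_0$. Let $J\to\infty$, and choose $j_0$ such that the sum is at most $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Take $j_0$ as in Proposition \ref{prop:apart} and such that $\theta_{j_0}\le\eps$. Part $(i)$ was checked in Section \ref{sec:construction}. If $b$ had a Brownian realization, Lemma \ref{lem:cosy} would give separated real-time couplings with $\bP(\kappa_{j_0}(X)\ne\kappa_{j_0}(X^u))\to0$. This contradicts Proposition \ref{prop:apart}.
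\end{proof}

\subsection{Stopping the density process}

\begin{proof}[Proof of Corollary \ref{cor:density}]
Let $b$ be the drift of Theorem \ref{thm:counter}, and let $Z$ be its density process \eqref{eq:density}. Put
\[
\tau:=\inf\{t:|Z_t-1|\ge\eps\}\wedge1,\qquad \hat b:=b\,\one_{[0,\tau]} .
\]
Then $\dd\Q^{\hat b}/\dd\PP=Z_\tau\in[1-\eps,1+\eps]$. Since $Z$ is continuous, $\tau>0$ almost surely.

Suppose that $\hat X$ is a Brownian realization of $\hat b$, driven by $W$. On the event $\{\tau(\hat X)>2^{-j}\}$, which is known at time $2^{-j}$, define $X^j:=\hat X$ on $[0,2^{-j}]$ and
\[
X^j_t:=\hat X_{2^{-j}}+W_t-W_{2^{-j}}+\int_{2^{-j}}^tb(s,X^j)\,\dd s,\qquad t\ge2^{-j}.
\]
This is an explicit recursion, because the drift on each window depends only on the previous window. On its event, $X^j$ solves \eqref{eq:sde} for $b$ on all of $[0,1]$. Uniqueness in the recursion shows that $X^{j+1}=X^j$ there. The events increase to a set of full probability, so the $X^j$ define an adapted solution for $b$ in the same Brownian filtration. This contradicts Theorem \ref{thm:counter}.

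Finally, we read backwards the first-order condition for optimal bridges in \cite{HT}. Let $\Gamma:=-\ell'(Z_\tau)$, which is bounded. If $\Q$ has density $Y$, then convexity gives
\[
\mathbb E^\Q[\Gamma]+\Ic_\ell(\Q|\PP)=\mathbb E^\PP\big[\ell(Y)-\ell'(Z_\tau)Y\big]\ge\mathbb E^\PP\big[\ell(Z_\tau)-\ell'(Z_\tau)Z_\tau\big].
\]
By strict convexity, equality holds only if $Y=Z_\tau$.
\end{proof}

\subsection{Generating Brownian motions at the critical exponent}

In this subsection Assumption \ref{ass:reg} holds and $\bP=\Q^b$. Constants may depend on $L$ and on $c_0:=1+2\sup|b|$. We first track $X$ by a process whose drift is delayed, so that its equation can be solved explicitly.

For $r\in(0,1)$, let $\beta(t,y):=b(t,y_{\cdot\wedge r\lfloor t/r\rfloor})$. Define $Y$, $D:=X-Y$ and $\rho$ by
\[
\dd Y_t=\beta(t,Y)\,\dd t+\rho_t\,\dd W_t,\qquad Y_0=0,
\]
where $\rho=-1$ on $\bigcup_k(\tau_k,\sigma_k]$ and $\rho=1$ elsewhere, with $\sigma_0:=0$ and
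\[
\tau_k:=\inf\{t\ge\sigma_{k-1}:|D_t|=r\},\qquad\sigma_k:=\inf\{t\ge\tau_k:D_t=0\}.
\]
Thus the coupling is synchronous until the distance reaches $r$, and then reflected until the paths meet. Writing $\Delta_t:=b(t,X)-\beta(t,Y)$, we have
\begin{equation}\label{eq:D}
\dd D_t=\Delta_t\,\dd t+(1-\rho_t)\,\dd W_t,\qquad|\Delta_t|\le c_0 .
\end{equation}
Each completed synchronous phase lasts at least $r/c_0$, so there are finitely many switches. Between switches, the delay lets us compute $Y$ step by step. Hence $Y$ is well defined and $\F$-adapted, and $\rho\in\Hc$.

\begin{proposition}\label{prop:track}
As $r\to0$, both $\sup_t|X_t-Y_t|$ and $\int_0^1\one_{\{\rho_t=-1\}}\,\dd t$ tend to $0$ in probability.
\end{proposition}

\begin{proof}
Let $N_t:=\#\{k:\tau_k\le t\}$ and $m(t):=r\,\bE[N_t]$. In a synchronous phase, $D$ moves from $0$ to $\pm r$ under its drift alone. Therefore
\begin{equation}\label{eq:count}
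m(t)\le\int_0^t\bE\big[|\Delta_s|\one_{\{\rho_s=1\}}\big]\,\dd s .
\end{equation}
Put $a_k:=\int_{\tau_k}^{\sigma_k\wedge1}|D_s|\,\dd s$. By \eqref{eq:D}, Lemma \ref{lem:exc} applies to $V=|D|$ after each $\tau_k$. Since $\{\tau_k\le t\}\in\Fc_{\tau_k}$, summing its third bound over $k$ gives
\[
\bE\big[\#\{k\le N_t:a_k>y\}\big]\le3m(t)y^{-1/3},\qquad0<y\le c_0^{-3}.
\]
By Lemma \ref{lem:sum}, the variable $S_t:=1\wedge(\sum_{k\le N_t}a_k)^{1/3}$ satisfies $\bE[S_t]\le C\Psi(m(t))$.

When $\rho_t=1$, we have $|D_t|\le r$ and $\|D\|_t\le r+\sum_{k\le N_t}a_k$. Let $o_r:=\sup_{|s-s'|\le r}|Y_s-Y_{s'}|$. We apply Assumption \ref{ass:reg} first to $X$ and $Y$, and then to $Y$ and its stopped version. This gives
\[
|\Delta_t|\one_{\{\rho_t=1\}}\le CS_t+c_0\wedge\big(\varpi(r)+Lr^{1/3}+\varpi(o_r)+Lo_r^{1/3}\big).
\]
The process $Y$ is a Brownian motion with a drift bounded by $c_0$, so $o_r\to0$ in probability. Thus \eqref{eq:count} yields
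\[
m(t)\le\eps_r+C\int_0^t\Psi(m(s))\,\dd s
\]
for some positive numbers $\eps_r\to0$. The function $\Psi$ is continuous and increasing, so Bihari's inequality gives $\int_{\eps_r}^{m(1)}\dd z/\Psi(z)\le C$. Since $\int_{0+}\dd z/\Psi(z)=\infty$, it follows that $m(1)\to0$.

We now sum the first two bounds of Lemma \ref{lem:exc} over $k$. For $r<R\le1/c_0$,
\[
\bP\Big(\sup_t|D_t|\ge R\Big)\le\frac{2m(1)}R,\qquad
\bE\Big[\int_0^1\one_{\{\rho_t=-1\}}\,\dd t\Big]\le\frac{2m(1)}R+R\,m(1).
\]
For fixed $R$, both right-hand sides tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
For $H\in\Hc$, let
\[
\err(H):=\inf_{\Phi}\bE\Big[1\wedge\sup_t|X_t-\Phi(B^H)_t|\Big],
\]
where $\Phi$ ranges over the Borel maps from $\Omega$ to $\Omega$.

\emph{Step 1: if $\err(H)=0$, then $B^H$ generates $\F$.} In this case $X$ is measurable with respect to the completion of $\sigma(B^H)$. The increments of $B^H$ after time $t$ are independent of $\Fc_t$. So for $A\in\Fc_t$ we have, almost surely,
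\[
\one_A=\bE[\one_A\,|\,B^H]=\bE[\one_A\,|\,B^H_s,\ s\le t].
\]

\emph{Step 2: the sets $\{\err<\eps\}$ are open.} If $H^n\to H$ in $\Hc$, then $B^{H^n}\to B^H$ uniformly in probability, by Doob's inequality. All these processes have law $\PP$. By Lemma \ref{lem:lusin}, the expectation above is continuous in $H$ for each fixed $\Phi$.

\emph{Step 3: the sets $\{\err<\eps\}$ are dense.} Consider processes of the form $H_t=g(t,X)$, where
\[
g(t,x)=\sum_ig_i(x_{\cdot\wedge t_i})\one_{(t_i,t_{i+1}]}(t)
\]
for a finite deterministic partition $(t_i)$ of $[0,1]$ and Borel maps $g_i:\Omega\to\{-1,1\}$. They are dense in $\Hc$, as one sees by approximating in $L^2$ with simple processes and taking signs. Fix such an $H$. With $Y$ and $\rho$ as above, put
\[
H^r_t:=\rho_t\,g(t,Y).
\]
Since $g^2=1$, we have
\[
\dd Y_t=\beta(t,Y)\,\dd t+g(t,Y)\,\dd B^{H^r}_t .
\]
This equation can be solved step by step on the common refinement of the two time grids. So $Y$ is a Borel function of $B^{H^r}$, and Proposition \ref{prop:track} gives $\err(H^r)\to0$.

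It remains to see that $H^r\to H$. Both $X$ and $Y$ are Brownian motions with drifts bounded by $c_0$. By Girsanov's theorem and the Cauchy--Schwarz inequality, each of them lies in a Borel set $A$ with probability at most $e^{c_0^2/2}\PP(A)^{1/2}$. Lemma \ref{lem:lusin} and Proposition \ref{prop:track} then show that $g_i(Y_{\cdot\wedge t_i})\to g_i(X_{\cdot\wedge t_i})$ in probability, and that $\rho\to1$ in $\Hc$. Hence $H^r\to H$.

By Baire's theorem, $\{\err=0\}=\bigcap_n\{\err<1/n\}$ is a dense $G_\delta$ subset of $\Hc$.
\end{proof}

\subsection{Failure of strong solvability}

\begin{proof}[Proof of Proposition \ref{prop:nostrong}]
Treat each window $I_j$ as a single cell, with functions $\psi_j$ and $\xi_j$. Keep $\theta_j=2^{-j^2}$, and put $\bar\mu_j:=\theta_j2^{-(j+1)/2}$. Let $f_j:\R\to[0,1]$ be a $2^j$-Lipschitz function such that $f_j(z+1)=1-f_j(z)$ for all $z$, and $f_j=1$ on $[2^{-j},1-2^{-j}]$. For a large $j_0$, define
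\[
\bar\kappa_j(x):=f_j\big(\xi_j(x)/\bar\mu_j\big),\qquad b(t,x):=\sum_{j\ge j_0}\theta_j\bar\kappa_{j+1}(x)\psi_j(t).
\]
By \eqref{eq:lip}, $\bar\kappa_j$ is $2^{j^2+3j+3}$-Lipschitz for $\|\cdot\|_{L^1(I_j)}$. As in \eqref{eq:holdcheck}, $b$ is a continuous drift and is $\alpha$-H\"older for every $\alpha<1$.

For any solution, \eqref{eq:xi} gives $\xi_j(X)/\bar\mu_j=\bar\kappa_{j+1}(X)+\zeta_j/\bar\mu_j$. By Lemma \ref{lem:gauss}, $\bar\kappa_j(X)\notin\{0,1\}$ with probability at most $8\cdot2^{-j}$. Moreover, $\zeta_j/\bar\mu_j$ modulo $2$ converges in total variation to the uniform law. So $\bar\kappa_j(X)$ equals each of $0$ and $1$ with probability tending to $1/2$.

Suppose that there is a strong solution. Apply the construction of Lemma \ref{lem:cosy} with $B=W$, constant $U$ and $u=2^{-J+1}$. Then $X$ and $X^u$ are independent on $[0,u]$, and their noises have the same increments afterwards. Let $A_j$ be the event $|\bar\kappa_j(X)-\bar\kappa_j(X^u)|=1$. By independence, $\bP(A_J)\to1/2$ as $J\to\infty$.

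For $j_0\le j<J$, the arguments of $f_j$ along the two paths differ by exactly $1$ on $A_{j+1}$. Hence $\bar\kappa_j(X^u)=1-\bar\kappa_j(X)$ there, and $\bP(A_{j+1}\setminus A_j)\le8\cdot2^{-j}$. It follows that $\liminf_{J}\bP(A_{j_0})\ge1/2-16\cdot2^{-j_0}>0$. This contradicts Lemma \ref{lem:cosy}.
\end{proof}

\appendix
\section{Appendix}

The following facts are standard, and we include their short proofs.

\begin{lemma}\label{lem:lusin}
Let $f$ be a Borel map between Polish spaces, and let $\lambda$ be a probability measure on its domain. Suppose that $Y_n\to Y$ in probability, and that $\bP(Y\in A)+\sup_n\bP(Y_n\in A)\to0$ as $\lambda(A)\to0$. Then $f(Y_n)\to f(Y)$ in probability.
\end{lemma}

\begin{proof}
By Lusin's theorem, $f$ is uniformly continuous on compact sets of $\lambda$-measure arbitrarily close to $1$. The variables $Y_n$ and $Y$ lie in such a set with probability close to $1$, uniformly in $n$.
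\end{proof}

\begin{lemma}\label{lem:gauss}
If $\zeta_1,\dots,\zeta_n$ are standard Gaussian variables with any joint law, then $\bE[\max_k\zeta_k^2]\le4\log(\sqrt2\,n)$. If $\zeta$ is Gaussian with variance at least $1$, then $\bP(\dist(\zeta,\frac12\Z)\le\delta)\le8\delta$ for all $\delta>0$.
\end{lemma}

\begin{proof}
By Jensen's inequality, $\exp(\bE[\max_k\zeta_k^2]/4)\le n\,\bE[e^{\zeta_1^2/4}]=\sqrt2\,n$. The density $p$ of $\zeta$ is unimodal and bounded by $1$, so $\sum_{k\in\Z}p(z+k/2)\le4$ for every $z$. Integrate this over $|z|\le\delta$.
\end{proof}

\begin{lemma}[\cite{AMS}]\label{lem:hash}
Let $p\le2^q$. There is a map $\chi:\{0,1\}^{4q}\to\{-1,1\}^p$ such that, if $\omega$ is uniform on $\{0,1\}^{4q}$, then
\[
\bP\big(|\langle\chi(\omega),w\rangle|\ge\tfrac12\big)\ge\tfrac3{16}\quad\text{for every }w\in\R^p\text{ with }|w|\ge1 .
\]
\end{lemma}

\begin{proof}
Identify $\omega$ with a polynomial $P_\omega$ of degree at most $3$ over the field with $2^q$ elements. Fix distinct points $z_1,\dots,z_p$ of this field and a nonzero linear form $\lambda$ from it to the two-element field. Put $\chi_i(\omega):=(-1)^{\lambda(P_\omega(z_i))}$. By Lagrange interpolation, any four of the $\chi_i$ are independent uniform signs. Hence $T:=\langle\chi(\omega),w\rangle^2$ satisfies $\bE[T]=|w|^2$ and $\bE[T^2]\le3|w|^4$. The Paley--Zygmund inequality gives $\bP(T\ge|w|^2/4)\ge(3/4)^2/3=3/16$.
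\end{proof}

\end{document}
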